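\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Hypersurfaces with homology sphere links]
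{Hypersurface singularities with integral homology sphere links are of splice type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an isolated hypersurface singularity in $\C^3$ whose link is an integral homology sphere is of splice type. It follows that its splice diagram satisfies the semigroup condition, and that the Casson Invariant Conjecture of Neumann and Wahl holds for all hypersurfaces. The proof degenerates $\C^3$ along valuations. To start the induction we have to work with virtual surfaces, whose sheets carry rational weights.
\end{abstract}
\maketitle

\section{Introduction}

The link of a normal surface singularity is a graph manifold, and a basic problem is to decide how much of the singularity can be read from it. Links that are integral homology spheres are classified by their splice diagrams \cite{EN}. For rational homology spheres, Pedersen \cite{Ped} showed that the splice diagram decides whether the manifold is a singularity link and that it determines the universal abelian cover. These are topological statements. The question behind them is whether the diagram also determines the equations.

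From a diagram satisfying their semigroup condition, Neumann and Wahl \cite{NW05a,NW05b} wrote down complete intersections with the given link, the singularities \emph{of splice type}. They first conjectured that every Gorenstein singularity with integral homology sphere link is of this form. That is false \cite{LMN}, and they then posed the problem for complete intersections; see \cite[Introduction and Conjecture 1]{NW05b} and \cite[\S3]{Wah}. Among hypersurfaces they settled the equations $z^n+g(x,y)=0$ \cite{NW05b}. A further family of complete intersections was treated in \cite{MV}. We solve the problem for all hypersurfaces.

\begin{mainthm}\label{thm1}
An isolated hypersurface singularity in $\C^3$ whose link is an integral homology sphere is of splice type. In particular its splice diagram satisfies the semigroup condition.
\end{mainthm}

Splice type singularities grew out of the Casson Invariant Conjecture \cite{NW90}. It says that for a complete intersection with integral homology sphere link, the Casson invariant of the link is one eighth of the signature of the Milnor fiber. It was proved for Brieskorn singularities in \cite{FS}, for $z^n+g(x,y)$ in \cite{NW90}, and for singularities of splice type by N\'emethi and Okuma \cite{NO}. Together with \cite{NO} and \cite{Nem}, Theorem \ref{thm1} gives the following.

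\begin{mainthm}\label{thm2}
The Casson Invariant Conjecture holds for hypersurfaces. The geometric genus, the Milnor number and the multiplicity of an isolated hypersurface singularity in $\C^3$ with integral homology sphere link are determined by the link.
\end{mainthm}

For rational homology sphere links, the corresponding conjectures on universal abelian covers and on Seiberg--Witten invariants fail already for hypersurfaces \cite{LMN}. We make no claim about complete intersections of higher codimension.

We prove Theorem \ref{thm1} by computing the graded ring of the valuation at each node and finding the end-curve functions in it. Several tools are classical: MacLane's augmented valuations \cite{Mac}, the approximate roots of Abhyankar and Moh \cite{AM}, and Teissier's degeneration of a plane branch to a monomial curve \cite{Tei}. Proposition \ref{class} is a weighted homogeneous relative of the Lin--Zaidenberg theorem \cite{ZL}.

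Section \ref{pre} fixes notation and proves a Lefschetz lemma. In Section \ref{cones} we classify certain graded rings with homology sphere links, and in Section \ref{adm} we show how to move from one such ring to the next. To find a first ring we must show that the leading forms of the equation are powers of irreducible polynomials. This is done in Section \ref{irr}, using the virtual surfaces of Section \ref{virt}. The two theorems are proved in Sections \ref{proof1} and \ref{proof2}.

\section{Preliminaries on Splice Diagrams and Valuations}\label{pre}

Throughout, $X=\{f=0\}\subset(\C^3,0)$ is an isolated singularity of multiplicity $m\ge2$ whose link is an integral homology sphere. We choose coordinates in which $f\in\C\{x_1,x_2\}[y]$ is a Weierstrass polynomial of degree $m$. Let $\OO=\C[[x_1,x_2,y]]$, with maximal ideal $\mathfrak m$.

The nodes of the splice diagram are the curves of the minimal good resolution that meet at least three others. There is at least one. The weights at a node are the determinants of its branches, and the leaves correspond to the branches that are strings. An \emph{end-curve function} for a leaf is a function on $X$ whose zero divisor has as strict transform a single smooth curve, transverse to the last curve of the string.

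\begin{thm}[{\cite[Theorem 4.1]{NW05b}}]\label{endcurve}
If a normal surface singularity with integral homology sphere link has an end-curve function for every leaf, then its splice diagram satisfies the semigroup condition and it is of splice type.
\end{thm}

We use the language of \cite{BFJ,Jon}. Let $\V$ be the space of semivaluations of $\OO$ centered at $\mathfrak m$, and put $\ell(v)=v(\mathfrak m)$. All functions of $v$ will be homogeneous, so one may normalize by $\ell=1$. A \emph{model} is a smooth blow-up of an $\mathfrak m$-primary ideal whose exceptional divisor has simple normal crossings. An exceptional $\Q$-divisor $D$ on a model defines the \emph{model function} $v\mapsto v(D)$.

We call this function \emph{convex}, \emph{concave} or \emph{harmonic} at $v$ if $D$ is nef, anti-nef or numerically trivial on the closure of the center of $v$. These are open conditions, and a maximum of convex functions is convex. If $\mathfrak a$ is $\mathfrak m$-primary, then $v(\mathfrak a)$ is concave. Every concave model function is a limit of functions $v(\mathfrak a)/k$, since nef divisors are limits of ample ones. A function is \emph{logarithmic} at a divisorial valuation $\mu$ if near $\mu$ it has the form $v(h)/k$ with $h\in\operatorname{Frac}\OO$. It is then harmonic at $\mu$.

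The boundary of the real oriented blow-up of a model is $S^5$, and after its corners are thickened it maps to the dual complex \cite{AC}. For $A\subset\V$ defined by inequalities between model functions, let $N(A)$ be the preimage of $A$. Its homotopy type is the same for all sufficiently high models. If $A$ is the full subcomplex spanned by some exceptional divisors, then $N(A)$ has the homotopy type of the part of the boundary lying over their union. We write $H_1(A)$ for $H_1(N(A);\Z)$, and call $A$ \emph{$1$-acyclic} if $N(A)$ is connected and $H_1(A)=0$. For large $M$, the set
\[
T_0=\{v(f)>M\ell(v)\}
\]
corresponds to a tubular neighborhood of the link of $X$, so it is $1$-acyclic.

\begin{lemma}\label{lef}
Let $\phi_0,\phi_1$ be model functions, both convex outside $T=\{\phi_0>0\}$. Then every component of $T'=T\cup\{\phi_1>0\}$ meets $T$. If $T$ is $1$-acyclic, so is $T'$.
\end{lemma}

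\begin{proof}
Take $C>\max(0,\phi_1/\ell)$ and put $\phi=\max(K\phi_0,\phi_1)$ with $K$ large. Then $T'=\{\phi>0\}$, the set $\{\phi>C\ell\}$ has the homotopy type of $T$, and $\phi$ is convex where $\phi\le C\ell$. On a model for $\phi$ and $\ell$, add to $\phi$ a small generic relatively ample divisor. We now pass from $T$ to $T'$ by adding exceptional divisors $E$ one at a time, in decreasing order of $c=\phi(E)/\ell(E)$.

The divisor of $\phi-c\ell$ does not contain $E$ and is ample on $E$. Write its restriction as $\UU-\LL$, where $\UU$ is supported on the divisors already added and $\LL$ on the others. Then $\UU\ne0$ and $\UU$ is positive on each of its components. By the Hodge index theorem $\UU$ is connected.

Up to homotopy, the new piece is a circle bundle over the open stratum of $E$, attached along the part over $\UU$. Take a connected cyclic cover of it that is trivial over $\UU$. It is trivial on the circle, so it comes from a branched cover of $E$ that splits near $\UU$. If its degree were greater than one, the copies of $\UU$ would be disjoint divisors of positive square. This is impossible. So restriction is injective on $H^1(\,\cdot\,;\Z/n)$ at each step, for every $n$.
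\end{proof}

Let $\mu$ be a divisorial valuation such that $R=\gr_\mu\OO$ is finitely generated and has factorial normalization $\bar R$. The blow-up $Y_\mu$ of its filtration is normal, with exceptional divisor $\Proj R$, and every $v\in\V$ has a center there. If $h_i\in\OO$ lift homogeneous generators of $R$, put
\[
Z_\mu(v)=\min_i v(h_i)/\mu(h_i).
\]
This is a concave model function, pulled back from $Y_\mu$. If $p=v(h)/k$ near $\mu$, we put $\ini_\mu(p)=\ini_\mu(h)^{1/k}$. This is a formal product of primes of $\bar R$ with rational exponents.

\begin{lemma}\label{cone}
Let $w$ be a concave model function.
\begin{enumerate}
\item[(a)] We have $w\ge w(\mu)Z_\mu$. On the valuations centered at a given point of $\Proj R$, either equality always holds or it never does.
\item[(b)] If $w$ is logarithmic at $\mu$, then $\ini_\mu(w)$ has nonnegative exponents, and the inequality is strict exactly over its zero set.
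\item[(c)] Assume in addition that $Z$ is concave, $T=\{w>Z\}$ is $1$-acyclic, $w$ is harmonic outside $T$, and $w(\mu)<Z(\mu)$. Then the link of $\{\ini_\mu(w)=0\}\subset\Spec R$ has $H_1=0$.
\end{enumerate}
In particular the link of $\{\ini_\mu(f)=0\}$ has $H_1=0$.
\end{lemma}

\begin{proof}
The inequality holds for $v(\mathfrak a)$, and hence for $w$. So $w-w(\mu)Z_\mu$ is given by an effective divisor that is anti-nef over $Y_\mu$. By the negativity lemma \cite[3.39]{KM}, each fiber over $Y_\mu$ lies in its support or misses it. This gives (a) and (b).

In (c), part (a) for $Z$ shows that $T\subset T'=\{w>w(\mu)Z_\mu\}$. By Lemma \ref{lef}, $T'$ is $1$-acyclic. The Rees algebra degenerates $\C^3$ to $\Spec R$. Since $R$ is reduced, the collapsing map from $S^5$ to the link of $\Spec R$ has connected fibers. By (b), $N(T')$ is the preimage of a regular neighborhood of the link in question, so $H_1(T')$ maps onto its first homology. For the last statement take $w=\min(v(f),(M+1)\ell)$ and $Z=M\ell$ with $M$ large.
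\end{proof}

\section{Homology Cones}\label{cones}

A \emph{homology cone} is a two-dimensional, finitely generated, positively graded domain $B$ whose link has $H_1=0$. An \emph{orbit} is a nonzero $\C^*$-orbit.

\begin{lemma}\label{shape}
A homology cone is homeomorphic to its normalization. Let $B$ be a two-dimensional graded domain and let $G\in B[u]$ be monic and homogeneous. If the link of $\{G=0\}$ has $H_1=0$, then $B$ is a homology cone. If moreover $\{G=0\}$ is reducible, then its components all contain one orbit $P$ and meet nowhere else, and the normalization of each has a single orbit over $P$.
\end{lemma}

\begin{proof}
A link is obtained from the link of the normalization by identifications along orbits. If $H_1=0$, the incidence graph of components and special orbits is a tree. In the irreducible case, an orbit covered $k$ times by its preimage gives a quotient $\Z/k$ of $H_1$. This proves the first statement. Any two components of $\{G=0\}$ meet, since their resultant has positive degree. This proves the last one.

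Suppose a connected finite cover of the link of $B$ becomes disconnected over $\{G=0\}$. Over that cover $G$ has two monic factors without common roots. Their resultant vanishes only at the vertex of a normal surface, which is impossible. So the map on $H_1$ is onto.
\end{proof}

By \cite{Neu}, the normalization $\bar B$ of a homology cone is a Brieskorn complete intersection with pairwise coprime exponents $d_i$, possibly a polynomial ring in two variables. It is factorial, so each orbit is the zero set of a homogeneous prime, and we use the same name for both. The \emph{exceptional} orbits, those with nontrivial isotropy, are among the Brieskorn variables $z_i$, and $z_i$ has isotropy of order $d_i$. For the effective grading, put $\Pi=\prod d_i$. Then $\OO(1)$ has degree $1/\Pi$ on $\Proj\bar B$, and a prime with isotropy $d$ has degree $\Pi/d$.

\begin{lemma}\label{hensel}
Let $B$ be a Cohen--Macaulay homology cone and let $h\in\bar B$ be homogeneous, with a power in $B$. Then $h$ lies locally in $B$ away from its zeros. If $B$ is smooth along these, then $h\in B$. If a prime of $\bar B$ lies in $B$, it generates a prime ideal of $B$.
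\end{lemma}

\begin{proof}
A unit has roots in the analytic local ring, and $B$ is unibranch. This gives the first claim, and the second follows by depth. For the third, $B/(h)$ is Cohen--Macaulay and has the same generic length as $\bar B/(h)$.
\end{proof}

\begin{prop}\label{class}
Let $\bar B$ be a normal homology cone, generated in degrees at most $\deg u$. Let $G\in\bar B[u]$ be monic and homogeneous with $\deg_uG>1$, and assume that $\bar B[u]/(G)$ is a homology cone. Then
\[
G=U^n-\psi^j,\qquad n>1,\quad\gcd(n,j)=1,
\]
where $\psi$ is a prime of $\bar B$, and one of the following holds.
\begin{enumerate}
\item[(I)] $U=u+\phi$ with $\phi\in\bar B$.
\item[(II)] $\bar B=\C[z_1,\psi]$, both $z_1$ and $\psi$ are exceptional, and $U=u^\kappa+cz_1^b$ with $\kappa>1$, $c\ne0$ and $\gcd(\kappa,bj)=1$.
\end{enumerate}
If $z\ne\psi$ is a prime and $G$ is reducible modulo $z$, then $\bar B=\C[z_1,\psi]$ with $z_1$ exceptional, and $z=z_1^a-\lambda\psi^{a'}$ with $\lambda\neq0$.
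\end{prop}

\begin{proof}
\emph{Step 1: removing reflections.} Make the grading of $\bar B[u]$ effective. Let $\kappa$ be the gcd of the degrees in $\bar B$, and let $g_i=\gcd(d_i,\deg u)$. Call a divisor a \emph{mirror} if a nontrivial element of $\C^*$ fixes it pointwise. The mirrors are $u=0$ if $\kappa>1$, and $z_i=0$ if $g_i>1$. Each mirror meets $\{G=0\}$ in a single orbit, since isotropy orders there are pairwise coprime.

Divide by the group generated by these reflections. The invariant ring is $R_0=B_0[u_0]$, where $u_0=u^\kappa$ and $B_0=\C[z_i^{g_i}]$ has exponents $d_i'=d_i/g_i$. It contains $G$. The generators of the group have fixed points on the link of $\{G=0\}$, so $R_0/(G)$ is again a homology cone.

Make the grading of $R_0$ effective, and put $e=\deg u_0$ and $q=\deg_{u_0}G$. Then $e$ is prime to all $d_i'$. The only orbits that can have isotropy are the $u_0$-axis, with order $e$, and $P_i=\{z_i=u_0=0\}$, with order $d_i'$. On $C=\Proj R_0/(G)$ the degree of $\OO(1)$ is $q/\prod d_i'$. It is also the inverse of the product of the isotropy orders on $C$. Hence
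\[
q=\prod_{P_i\notin C}d_i'.
\]
If $q=1$, then $G=u^\kappa-\phi$ with $\kappa>1$. The mirror $u=0$ shows that $\phi$ is a power of a prime, and we are in case (I). Assume $q>1$. Then $d=\deg G=qe$ is the product of the pairwise coprime orders $a_1,\dots,a_k>1$ of the exceptional orbits off $C$.

\emph{Step 2: if $k\ge2$, then $k=2$ and $G=A_1^{a_1}-A_2^{a_2}$ with $A_i\in R_0$.} The group $C_d$ of $d$th roots of unity acts on the normal affine surface $F=\{G=1\}$. The quotient $\Proj R_0\setminus C$ has Euler characteristic $3-2=1$. So for a character $\zeta$ of $C_d$,
\begin{equation}\label{euler}
\chi(F)_\zeta=1-\#\{i:\zeta|_{C_{a_i}}\ne1\},\qquad
\chi(F)=d\Big(1-\sum_i\big(1-\tfrac1{a_i}\big)\Big)<0.
\end{equation}
Thus every rank one local system on $F$ has nonzero $H^1$. The singular points of $F$ are copies of the vertex of $B_0$. They are resolved by trees of rational curves, which does not change these groups.

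Arapura's theorem (\cite[V.1.6, V.1.7]{Ara}, see also \cite[\S3]{Dim}) says that a positive-dimensional component through $1$ of the locus of rank one local systems with $H^1\ne0$ is pulled back from a smooth curve $\CC$ with $\chi(\CC)<0$. The map to $\CC$ is surjective with connected generic fiber, and $h^1=-\chi(\CC)$ at a generic point of the component. We get a map $F\to\CC$ that is an isomorphism on $H^1(\,\cdot\,;\C)$, and $\chi(F)\ge\chi(\CC)$. This map is determined by the Albanese map of a resolution, so $C_d$ acts on $\CC$. By \eqref{euler} a faithful character occurs in $H^1$, so the action is faithful.

Passing to quotients gives a pencil $\Proj R_0\dashrightarrow\PP^1$ with irreducible generic member and base points only on $C$. The cover $F$ is totally ramified along $C$. So $C$ lies in one member, say over $\infty$, and the compactification of $\CC$ is totally ramified there. The curve $\CC/C_d$ is $\PP^1$ or $\PP^1\setminus\{\infty\}$. A branch point of order $b$ other than $\infty$ gives a member that is a $b$th power in $R_0$.

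The link of $R_0$ is the join of a connected space with a circle, so it is simply connected. It remains so after removing the base locus, which has real codimension four and lies in the smooth part. So the pencil lifts to every finite orbifold cover of $\PP^1$, with cone points given by the multiple members. Since the generic member is irreducible, there is no nontrivial cover of this kind. Hence there are at most two multiple members, and their multiplicities are coprime.

Let $b_1,b_2$ be the branching orders away from $\infty$, so that $b_1b_2=d$. For $\zeta\ne1$ we have $h^1(\CC)_\zeta=\#\{i:\zeta|_{C_{b_i}}\ne1\}-1$. Comparison with \eqref{euler} gives $k=2$ and $\{b_1,b_2\}=\{a_1,a_2\}$. If $\CC$ were complete we would have $\chi(\CC)=\chi(F)+1$. So it is not, and the member over $\infty$ is a power of $G$. It is not multiple, so it is $G$. This proves the claim.

\emph{Step 3: the cases.} Let $P_1$ be an exceptional orbit off $C$. One of $G,A_1,A_2$ has degree $d_1'$ and does not vanish on $P_1$. Every prime of $B_0$ that does not vanish there has degree divisible by $d_1'$, and equality forces $B_0$ to have at most two exceptional orbits. So
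\[
B_0=\C[Z_1,Z_2],\qquad \deg Z_1=d_2'\ge1,\quad\deg Z_2=d_1',
\]
and the element in question is $Z_2$ modulo $u_0$.

Suppose first that $P_2$ is exceptional and off $C$. Then $e=1$ and $G=Y_1^{d_1'}-Y_2^{d_2'}$ with $Y_i\equiv Z_i$ modulo $u_0$. We may assume $d_2'<d_1'$. Both $Z_i=0$ are mirrors, since otherwise $Z_i$ is a minimal generator of $\bar B$ of degree greater than $\deg u$. The normalization of $R_0/(G)$ is $\C[\sigma,u_0]$, with $Y_1=\sigma^{d_2'}$ and $Y_2=\sigma^{d_1'}$. In it each $Z_i$ must be a power of a linear form. As $Z_1=\sigma^{d_2'}-cu_0^{d_2'}$, we get $c=0$. Then $Z_2$ has no term linear in $\sigma$, so $Z_2=\sigma^{d_1'}$. This gives $G\in B_0$, a contradiction.

So $q=d_1'$, and we can write $G=(u_0+\phi)^q-Y^e$ with $\phi\in B_0$ and $Y\equiv Z_2$ modulo $u_0$. This includes the case $k=1$, where $e=1$ and we take $\phi=0$. If $e>q$, then $Y=Z_2$.

Let $e<q$. The degree hypothesis gives a mirror over an orbit of $B_0$ other than $Z_1$. The normalization of $R_0/(G)$ is $\C[Z_1,\sigma]$, where $u_0+\phi=\sigma^e$ and $Y=\sigma^q$. In it $Z_2-\sigma^q$ is a polynomial in $Z_1$ and $\sigma^e$, of lower degree in $\sigma$. Suppose $d_2'>1$ and the mirror is $Z_2^{d_2'}=\lambda Z_1^q$ with $\lambda\ne0$. Then
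\[
Z_2^{d_2'}=\lambda Z_1^q+(\sigma^{d_2'}-cZ_1)^q,
\]
which is impossible because the right side has a simple factor. So, after replacing $Z_2$ by $Z_2-\lambda Z_1^q$ if $d_2'=1$, the mirror is $Z_2=0$. Hence $Z_2=(\sigma+cZ_1)^q$, where $c=0$ unless $d_2'=1$. If $e>1$, the term linear in $\sigma$ shows that $c=0$. If $e=1$, then $G=(u^\kappa+cZ_1)^q-Z_2$. This is case (I) if $c=0$ or $\kappa=1$. Otherwise $C$ has $q$ points over every orbit other than $Z_1,Z_2$, so there are no further mirrors and we are in case (II).

There remains $G=(u^\kappa+\phi)^q-Z_2^e$ with $e>1$. This is case (I) unless $\kappa>1$ and $\phi\ne0$. In that case the mirror $u=0$ shows that $Z_2^e-\phi^q$ is a power of a prime. Since $Z_1$ divides $\phi$ and $\gcd(e,d_2')=1$, we get $\phi^q=Z_2^e-(Z_2-\lambda Z_1^q)^e$ with $\lambda\ne0$. Again the right side has a simple factor, which is impossible.

\emph{Step 4: the last statement.} In case (II), $G$ is irreducible modulo $z_1$, and there is nothing more to prove. In case (I) the normalization is $\bar B[\psi^{1/n}]$. If $\bar B$ has at least two exceptional orbits other than $\psi$, this Brieskorn ring has homology sphere link only if $n$ is prime to their orders. In $\bar B/(z)=\C[t]$ we have $\psi=ct^i$, where $i$ is the product of the isotropy orders of the orbits other than $z$ and $\psi$. So $G$ is irreducible modulo $z$ unless $\gcd(n,i)>1$. This leaves only the stated case.
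\end{proof}

Recall that a monic polynomial $G$ of degree $nk$ over a $\Q$-algebra has a unique \emph{approximate $n$th root}: a monic $U$ over the same ring with $\deg(G-U^n)<nk-k$. In Proposition \ref{class}, $U$ is the approximate $n$th root of $G$. So if $G$ has coefficients in a subring $B$ with normalization $\bar B$, then $U\in B[u]$ and $\psi^j\in B$.

\begin{lemma}\label{split}
In Proposition \ref{class}, assume that $G\in B[u]$, where $B$ is a Cohen--Macaulay homology cone containing a power of each exceptional prime. If $G$ is reducible modulo $z\ne\psi$, then $B$ is smooth along $z$. If also a power of $z$ lies in $B$, then $B$ has dimension at least two in degree $\deg z$.
\end{lemma}

\begin{proof}
We have $z=z_1^a-\lambda\psi^{a'}$, and powers of $z_1$ and $\psi$ lie in $B$. A power of $z_1^a/\psi^{a'}$ is therefore regular on $\Proj B$ at the point $z$, and it is unramified there on the normalization. The orbit is free, so $B$ is smooth along it. In the second statement, $z\in B$ by Lemma \ref{hensel}. Then $\psi^{a'}=(z_1^a-z)/\lambda$ lies locally in $B$ both where $\psi\ne0$ and where $z_1\ne0$. So it lies in $B$.
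\end{proof}

\begin{defn}
A \emph{frame} in $B$ of a prime $z$ of $\bar B$ is a sequence $V_0,\dots,V_q\in B$ of powers of $z$, whose exponents have gcd one, such that:
\begin{itemize}
\item the $V_i$ generate the prime ideal of the orbit in $B$;
\item the ring $\C[V_0,\dots,V_q]\subset B$ is presented by relations $E_i=V_i^{n_i}-M_i$ for $1\le i\le q$, with $M_i$ a monomial in $V_0,\dots,V_{i-1}$;
\item $\deg V_0\le\deg V_1$ and $\deg E_i<\deg V_{i+1}$, whenever these terms are defined.
\end{itemize}
\end{defn}

By Lemma \ref{hensel}, a prime that lies in a Cohen--Macaulay $B$ is its own frame. Every power of $z$ is $\prod V_i^{\alpha_i}$ with $\alpha_0\in\Z$ and $0\le\alpha_i<n_i$ for $i\ge1$. The inequalities give $\sum_{i\ge1}(n_i-1)\deg V_i<\deg E_q$. Therefore
\begin{equation}\label{conductor}
z^k\in\C[V_0,\dots,V_q]\quad\text{if }\deg z^k\ge\deg E_i\text{ for all }i.
\end{equation}

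\section{Admissible Valuations}\label{adm}

\begin{defn}
A valuation $\mu\in\V$ with rational values is \emph{admissible} if $R=\gr_\mu\OO$ has the form $B[u]$, where
\[
B=S[V_0,\dots,V_r]/(E_1,\dots,E_r),
\]
and the following hold. The ring $S\subset\C[t]$ is a numerical semigroup ring. Each $E_i\in S[V_0,\dots,V_i]$ is monic in $V_i$. Writing $V_{r+1}=u$, we have $\deg V_0\le\deg V_1$ and $\deg E_i<\deg V_{i+1}$. The leading form $G=\ini_\mu(f)$ is monic in $u$, up to a constant, and $\deg_uG\le m$. Finally, $\mu$ is of one of two kinds:
\begin{itemize}
\item \emph{root}: $S=\C[t]$, and $t,V_0$ are the initial forms of $x_1,x_2$ and have equal degree;
\item \emph{thin}: $S$ has an element of positive degree less than $\deg V_0$, and $B/S_+B$ is a domain.
\end{itemize}
The \emph{level} of $\mu$ is $\mu(f)/\ell(\mu)$.
\end{defn}

If $\mu$ is thin, then $t$ is a prime of $\bar B$, and $\ell>\ell(\mu)Z_\mu$ exactly over $t=0$.

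\begin{lemma}\label{good}
If $\mu$ is admissible, then $B$ is a Cohen--Macaulay homology cone and $\bar B$ is generated in degrees at most $\deg u$. Every singular or exceptional orbit of $B$, except possibly $t$ in the thin case, has a frame whose relations have degree less than $\deg u$.
\end{lemma}

\begin{proof}
Put $B_i=S[V_0,\dots,V_i]/(E_1,\dots,E_i)$. These are Cohen--Macaulay domains. The last statement of Lemma \ref{cone} does not use factoriality, so by Lemma \ref{shape} they are all homology cones. We prove the other claims for $B_i$, with $V_{i+1}$ in place of $u$. They hold for $B_0=S[V_0]$.

For the step, we may assume that $E_i$ is not linear in $V_i$. Write $E_i=U^n-\psi^j$ by Proposition \ref{class}. The normalization of $B_i$ is generated over $\bar B_{i-1}$ by $V_i$ and $\tau$, where $\tau^n=\psi$ and $\tau^j=U$. Their degrees are less than $\deg V_{i+1}$. In the thin case $\psi\ne t$, since $t$ stays prime.

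Consider a singular or exceptional orbit of $B_i$. It is $\tau$, or it is $V_i$ in case (II), or it lies over a singular or exceptional orbit $z\ne\psi$ of $B_{i-1}$. The prime $V_i$ is its own frame. For $z$, Proposition \ref{class} and Lemma \ref{split} show that $E_i$ is irreducible modulo $z$, so the old frame is still a frame.

For $\tau$, note that $\psi$ has a frame: either it is singular, or it lies in $B_{i-1}$ by Lemma \ref{hensel}. By \eqref{conductor}, $\psi^j$ is a monomial in this frame. Append $U$ with the relation $U^n=\psi^j$. If the result is the pair $\psi,U$, order it by degree.
\end{proof}

\begin{cor}\label{thin}
Let $\mu$ be thin, and let $G_0\in B[u]$ be monic with $B[u]/(G_0)$ a homology cone. Then $\{G_0=t=0\}$ is a single orbit.
\end{cor}

\begin{proof}
Otherwise $t\ne\psi$ in Proposition \ref{class} and $G_0$ is reducible modulo $t$. By Lemma \ref{split}, $B$ has two independent elements of degree $\deg t$. But $\deg t<\deg V_0$.
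\end{proof}

Root valuations come from MacLane's algorithm \cite{Mac}. The $\mathfrak m$-adic valuation is admissible, with $u=y$. Suppose that at the current valuation $G=G_0^e$, with $G_0$ prime in $\bar B[u]$. Let $h$ be the approximate $e$th root of $f$ in $y$, so that $\ini_\mu(h)=G_0\in R$. For $\gamma>\mu(h)$, the augmented valuation is
\[
\sum a_ih^i\mapsto\min_i(\mu(a_i)+i\gamma),\qquad\deg_ya_i<\deg_yh.
\]
Its graded ring is $(R/(G_0))[u']$.

If $e>1$, write $f=h^e+\sum_{i\ge2}a_ih^{e-i}$ and take $\gamma=\min\mu(a_i)/i$. The new valuation is admissible, and its leading form is monic of degree $e$ and is not an $e$th power. If $e=1$, then $h=f$ and any rational $\gamma$ gives the leading form $u'$. So the algorithm ends at a root valuation where either $G=u$ or $G$ has at least two prime factors. We exclude the second outcome in Section \ref{irr}.

The next lemma moves from one admissible valuation to another by zooming in on an orbit.

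\begin{lemma}\label{zoom}
Let $\mu$ be admissible. Let $V'=(V_0',\dots,V_q')$ be a frame of a prime $\psi$, with relations $E_i'$ of degree less than $\deg u$, and with $\psi\ne t$ if $\mu$ is thin. Let $U\in R$ be homogeneous and monic in $u$. Assume that $S'=R/(V',U)$ is a domain and that $G\in\Lambda=\C[V'][U]$. If $q=0$, assume that $\deg\psi\le\deg U$ or that $U$ does not divide $G$.

Lift $V'$, $U$ and monomial generators $s_i$ of $S'$ to $\OO$. Let $\mu_\rho$ be the filtration in which $V'$ and $U$ keep their degrees and those of the $s_i$ are multiplied by $\rho$. Then $\mu_1=\mu$, and there is a rational $\rho_0\in[0,1)$ with the following properties, for rational $\rho$.
\begin{enumerate}
\item[(a)] For $\rho_0<\rho<1$, $\mu_\rho$ is a thin admissible valuation with graded ring $S'\otimes\Lambda$ and leading form $G$.
\item[(b)] If $\rho_0>0$, then $\mu_{\rho_0}$ is thin and admissible. Modulo $S'_+$ its graded ring is $\Lambda$ and its leading form is $G$.
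\end{enumerate}
Along an infinite succession of such segments, or along a segment with $\rho_0=0$, the ratio $\mu(f)/\deg t$ tends to infinity.
\end{lemma}

\begin{proof}
The elements $s_i,V',U$ generate $R$. So each element of $\OO$ is a series in their lifts whose monomials have weight at least its value. For a monomial, let $a$ be the weight of its $s$-part and $b$ that of the rest. Its $\mu_\rho$-weight is $\rho a+b$.

A relation of $S'$ of degree $d$ lifts to a series of monomials with $a+b\ge d$, where $b>0$ in case of equality. For $\rho<1$ they all have weight greater than $\rho d$, so the relation holds in the graded ring. Each of $E_i'(V')$ and $f-G(V',U)$ is a series of monomials with $a+b>d$, where $d$ is the degree of $E_i'$ or $G$. Let $\rho_0$ be the maximum of $(d-b)/a$ over the monomials with $b<d$, and zero if there are none.

For $\rho>\rho_0$ the graded ring is thus a quotient of $S'\otimes\Lambda$. At $\rho_0$, the $E_i'$ and $G$ acquire terms with $a>0$ and $b<d$. By the inequalities for a frame, the new terms of $E_i'$ involve only $S'$ and $V_0',\dots,V_i'$, and $E_i'$ stays monic in $V_i'$. The ring presented by the new relations is a domain, since its filtration by $b$ has graded ring $S'\otimes\Lambda$.

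In both cases a three-dimensional domain maps onto the graded ring, which has dimension three. So they are equal, and $\mu_\rho$ is a valuation. The same argument for the filtration of $R$ by $b$ shows that one set of monomials gives a basis for all $\rho$. In particular $\mu_\rho(h)$ is piecewise linear in $\rho$ for every $h$.

The leading form is monic in $U$. If $q=0$ and $\deg\psi>\deg U$, it is also monic in $\psi$, of smaller degree, and we exchange the two variables. Some element of $R$ of least positive degree is nonzero in $S'$, so $\mu_\rho$ is thin for $\rho<1$.

For the last statement, $\mu(f)$ is constant and $\deg t$ strictly decreases. At a thin valuation let $e$ be the gcd of the degrees of $V_0,\dots,V_r,u$, and put $N=\mu(f)/e$. The new variables do not vanish identically on $t=0$, so their degrees are multiples of $e$. Hence $N$ never exceeds its first value $N_1$. At the end of a segment, a new term gives $k\deg t=ie$ with $k\in\Z$ and $1\le i\le N$. So $\mu(f)/\deg t\in\frac1{N_1!}\Z$ there.
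\end{proof}

For $v\in\V$, compare the least of the numbers $v(V_i')/\deg V_i'$ and $v(U)/\deg U$ with the least of the $v(s_i)/(\rho\deg s_i)$. The center of $v$ for $\mu_\rho$ is the point $V'=U=0$ if the first is larger. It lies on $t=0$ if the second is larger.

\section{Virtual Surfaces}\label{virt}

We now use the projection to the $(x_1,x_2)$-plane. Let $\T$ be the valuative tree of this plane, whose \emph{root} is the multiplicity valuation. For $\nu\in\T$, let $y_1,\dots,y_m$ be the zeros of $f$ over an algebraic closure of the completed residue field. They determine points of $\V$ lying on $X$, which we call \emph{sheets}. The fiber of $\V$ over $\nu$ is a tree whose points are Galois orbits of closed discs in the $y$-line, and limits of these. Moving \emph{down} means passing to smaller discs.

Let $\T_0\subset\T$ be the finite tree spanned by the root and the branches of the discriminant. Off $\T_0$ the configuration of the $y_j$ does not change. We subdivide $\T_0$ at the divisors of an embedded resolution, and further so that over each edge the numbers $\nu(y_i-y_j)$ are linear and have a constant ordering.

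The discs over $\T_0$ that contain a sheet form a finite two-dimensional complex $\K$. By its \emph{edges} and \emph{vertices} we mean the loci of smallest discs containing two given zeros, over the edges and vertices of $\T_0$. All functions and sets in this section are pulled back from $\K$ by the natural retraction.

A \emph{tube} is an open set $T$, defined by a model function, that is a union of open discs each containing a sheet. Its \emph{graph} is $\Gamma=\partial T\cap\K$. Unless stated otherwise we assume that $\Gamma$ contains no vertex of $\K$.

Contracting the discs describes $N(T)$ up to homotopy. Over a vertex of $\T_0$, a point $x\in\Gamma$ gives a Seifert piece. It covers the corresponding piece of $S^3$, and is fibered over a punctured curve $D_x$. Each edge of $\Gamma$ gives a torus. Where $\Gamma$ crosses an edge of $\K$, it has one \emph{outer} side, where the disc is larger, and one or more \emph{inner} sides. The inner tori are attached to the outer one by finite coverings. A crossing with at least two inner sides is a \emph{fork}. If $T$ is $1$-acyclic, then $\Gamma$ is a tree and the curves $D_x$ are rational.

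A \emph{unit} on an open set $A$ is a function that is locally $\sum c_iv(h_i)$, with $c_i\in\Q$ and invertible analytic functions $h_i$, the local products agreeing up to factors close to $1$. The arguments of the $h_i$ define a class in $H^1(N(A);\Q)$, so a unit has a \emph{degree} on each loop. A unit on a tube is constant on its discs. On the torus of an edge, classes correspond to linear functions on the edge, and $\ell$ is an integral class.

\begin{lemma}\label{side}
Let $T$ be a $1$-acyclic tube without forks. Cut it at a general point of an edge into two halves $Y$ and $Y'$. Then $H_1(Y)=\Z$, and a generator $\sigma$ of $H^1(Y;\Z)$ is a positive unit. The ratio $\sigma/\ell$ does not increase as one moves from the cut into $Y$. It strictly decreases at the cut if and only if $Y$ has a point over the root. If $Y'$ has a point over the root, then $\sigma\le\ell$ at the cut.
\end{lemma}

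\begin{proof}
We construct a unit $h$ with these monotonicity properties, working from the ends of $Y$ towards the cut. At a vertex $x$, scale the units on the branches already treated so that $h(x)=\ell(x)$. The slopes of $h/\ell$ must form a $\Q$-divisor on the rational curve $D_x$. Its degree is zero if $x$ is not over the root. It has a prescribed positive degree if $x$ is over the root, since a generic linear form has zeros there. The slopes into the treated branches are at most zero. So the remaining slope is at least zero, with the stated criterion for strictness. Across an edge of $\K$ we continue $h$ linearly.

By Mayer--Vietoris, $H_1$ of the cutting torus maps onto $H_1(Y)\oplus H_1(Y')$. Both summands have positive rank, so the map is an isomorphism and both are $\Z$. The positive generators $\sigma,\sigma'$ form a basis on the torus, so $\ell=c\sigma+c'\sigma'$ with integers $c,c'$. If $Y'$ has a point over the root, monotonicity gives $c>0$ and $c'\ge0$.
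\end{proof}

A \emph{weight} $\omega$ assigns a nonnegative rational number to each sheet. The weight of a disc is the sum of $\omega(y_j)$ over the zeros in it. Put
\[
p_\omega(v)=\sum_j\omega(y_j)\,v(y-y_j).
\]
We require $\omega$ to be locally constant, except that it may be redistributed inside finitely many closed discs over vertices of $\T_0$, preserving the weight of each. Away from these discs and the sheets of positive weight, $p_\omega$ is a unit, given by local factors of $f$. It is harmonic there, and logarithmic at divisorial points. A disc is a \emph{branch point} for $\omega$ if at least two Galois orbits of its maximal open subdiscs have positive weight.

\begin{defn}
A \emph{virtual surface} $W=(\omega,w,Z)$ consists of a weight $\omega$ with $\sum_j\omega(y_j)=m$ and two concave model functions $w,Z$, subject to the following conditions. The set $T=\{w>Z\}$ is a $1$-acyclic tube without forks. It contains the sheets of positive weight and the discs where $\omega$ is redistributed. Its maximal discs have positive weight. Finally, $w=p_\omega$ near the complement of $T$.

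We call $w/\ell$ the \emph{level}. A \emph{rising edge} is an edge of branch points outside $\bar T$ on which the level is not constant.
\end{defn}

For large generic $M$, the triple $W_0=(1,\min(v(f),(M+1)\ell),M\ell)$ is a virtual surface. Indeed, the graph of $T_0$ crosses edges of $\K$ only near the ramification curves. There $X$ is smooth, so the sheets that come together form one Galois orbit.

Let $\mu\notin\bar T$ be a vertex of $\K$ of level $s$, and let $E$ be its divisor on a high model. The projection makes $E$ a ruled surface. Its horizontal curves correspond to the upward direction at $\mu$ and to the orbits of open subdiscs. Write the divisor of $w-s\ell$ on $E$ as $\UU-\LL$, with $\UU$ and $\LL$ effective and disjoint. The horizontal curves of $\UU$ are the subdiscs of positive weight. The divisor $\LL$ is connected, since the level does not increase upwards.

\begin{lemma}\label{branch}
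Suppose $\mu$ is a branch point and no rising edge leaves $\mu$ with increasing level. Then $\mu$ is not over the root, and $\UU$ is disconnected. Its connected components and $\LL$ are nef, numerically proportional and of square zero.
\end{lemma}

\begin{proof}
Suppose two horizontal curves lie in one component of $\UU$. Then two such curves are joined within a fiber. In the corresponding direction their sheets lie in a common disc of level greater than $s$. The disc where they separate traces out a rising edge, against the assumption. So $\UU$ is disconnected.

The divisor $\UU-\LL\equiv-s\ell|_E$ is nef, so each component of $\UU$ is nef. By the Hodge index theorem they are proportional and of square zero. Over the root, $-\ell|_E$ is a positive multiple of the fiber, which would give $\UU^2>0$. Elsewhere it is zero, so $\LL\equiv\UU$.
\end{proof}

Now assume that $W$ has a rising edge. Let $s$ be the largest level reached at the end of one, and let $\mu_*$ be such an end. It lies outside $\bar T$, because $T$ has no forks. Let $\Delta$ be the part of the fiber at and below $\mu_*$. For small $\epsilon$ of either sign put
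\[
T^\epsilon=T\cup\{w>(s+\epsilon)\ell\}.
\]
These tubes are $1$-acyclic by Lemma \ref{lef}, and have no forks if $\epsilon>0$. As $\epsilon$ increases to zero, their graphs collapse to the graph of $T^0$. This is therefore a tree, and it passes through the vertex $\mu_*$.

The components of this tree minus $\mu_*$, together with the discs below them, are the \emph{sides}. Each side starts in a \emph{direction} at $\mu_*$, that is, in a fiber of the ruled surface $E$. In the direction of a rising edge ending at $\mu_*$, at least two sides start. Fix such a direction and call these sides \emph{colors}.

For a color $\beta$, let $a_\beta$ be its share of the weight in this direction. Let $\omega_\beta$ be $\omega$ on $\beta$, zero on the other colors, and $a_\beta\omega$ on all other sheets. Outside $\bar T^0$ put
\[
\xi_\beta=p_{\omega_\beta},\qquad g_\beta=w-\xi_\beta.
\]
If $\omega_\beta=a\omega$ on a side, then $\xi_\beta-aw$ extends as a unit over that side. This defines $\xi_\beta$ and $g_\beta$ everywhere outside $\Delta$, and $g_\beta$ is a unit on $\beta$. Finally put
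\[
\theta_\beta=\xi_\beta(\mu_*)/w(\mu_*),\qquad R_\beta=\{\xi_\beta>\theta_\beta w\},
\]
where the value at $\mu_*$ is the limit from outside $T^0$. Both the $a_\beta$ and the $\theta_\beta$ are positive and sum to one.

\begin{prop}\label{color}
The vertex $\mu_*$ is not a branch point, and $a_\beta=\theta_\beta$ for every color. Moreover:
\begin{enumerate}
\item[(a)] On a loop in $N(R_\beta\setminus\bar T^0)$, the degree of $g_\beta$ is zero or has absolute value greater than $(1-\theta_\beta)m$.
\item[(b)] Consider a disc of positive weight outside $T^0$. Either it lies in some $R_\beta$ and all its weight is on sheets of color $\beta$, or it is \emph{mixed}, meaning that $\xi_\beta=\theta_\beta w$ for all $\beta$.
\item[(c)] The colors all separate along a single edge ending at $\mu_*$. On the side $\beta$ we have $g_\beta<(1-\theta_\beta)s\ell$, and this side has a sheet of positive weight over the root.
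\item[(d)] For small $\delta>0$, the union of the side $\beta$ with $\{\xi_\beta>(1+\delta)\theta_\beta w\}$, cut off near $\Delta$, has $H_1=\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $0<\epsilon\ll\delta\ll1$. In this proof we replace $w$ by $\min(w,(s+2\epsilon)\ell)$, which changes nothing outside $T^\epsilon$. Put
\[
\Omega^\pm=\{\pm(\xi_\beta-\theta_\beta w)>\delta\theta_\beta w\}.
\]
These sets stay away from $\Delta$. Their defining functions, truncated below by a small negative multiple of $\ell$, are model functions that are convex outside $T^\epsilon$. By Lemma \ref{lef}, the union of $T^\epsilon$ with any components of $\Omega^\pm$ is $1$-acyclic. We cut the edges of the graph of $T^\epsilon$ that leave $\Delta$, at a distance between $\epsilon$ and $\delta$ in order of magnitude. The cuts miss $\Omega^\pm$, so each of them must separate such a union.

\emph{Step 1: $\mu_*$ is not a branch point.} Otherwise Lemma \ref{branch} applies, by the choice of $s$. The graph of $T^\epsilon$ then has two vertices $x,x'$ in $\Delta$. The first edge of a side corresponds to a curve on $E$ that meets $\UU$, and hence meets every component of $\UU$ and also $\LL$. So every side receives edges from both $x$ and $x'$.

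Let $\Theta$ be the divisor of $\xi_\beta-\theta_\beta w$ on a neighborhood of $\LL$ in $E$. It has degree zero on each curve of $\LL$. The equation $\Theta\cdot\LL=0$ says that a positive combination of the slopes of $\xi_\beta-\theta_\beta w$ along the sides vanishes. If all these slopes were zero, $\Theta$ would be a multiple of $\LL$ by Zariski's lemma. Then $\omega_\beta$ would have the same share in all discs of level less than $s$ near $\mu_*$, which is false.

So at least two sides have nonzero slope. One of them is not used by the path from $x$ to $x'$ in the graph. On that side $\Omega^+$ or $\Omega^-$ joins the edges from $x$ and $x'$. Then the first cut on the path does not separate, a contradiction.

\emph{Step 2: divisibility.} Assume $a_\beta\le\theta_\beta$. Then $\xi_\beta-(1+\delta)\theta_\beta w$ is convex except possibly in the part of $T^\epsilon$ on the side $\beta$. Indeed, on the other sides it is a unit plus a negative multiple of $w$. By Lemma \ref{lef} with empty $T$, every component $\Omega$ of $\Omega^+$ meets that part. Since the cuts separate, $\Omega$ meets $T^\epsilon$ only in the half $Y$ beyond one cut. Let $Y'$ be the other half.

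The function $g_\beta$ is a unit on $Y\cup\Omega$, and $Y\cup\Omega\cup Y'$ is $1$-acyclic. As in Lemma \ref{side}, $H_1(Y\cup\Omega)=\Z$, and the generator $\sigma$ of $Y$ extends to an integral class on $Y\cup\Omega$. Write $g_\beta=n\sigma$ with $n\in\Q$.

Let $m'>0$ be the total weight of $\omega-\omega_\beta$. This weight vanishes on $\beta$, so $Y'$ has a point over the root, and $\sigma\le\ell$ at the cut. We have $v(y-y_j)\ge\ell(v)$ for all $j$, because $f$ has multiplicity $m$. At $\mu_*$ the inequality is strict for the zeros in the disc, since $s>m$. Hence $g_\beta>m'\ell$ near $\mu_*$, and so
\[
n>m'.
\]
Letting $\delta$ tend to zero, we see that $g_\beta$ has no degree in $(0,m']$ on a loop in $N(R_\beta\setminus\bar T^0)$.

\emph{Step 3.} On a circle in the $y$-line around a disc, the degree of $g_\beta$ is the weight of the disc for $\omega-\omega_\beta$. This lies in $[0,m']$, so it is zero for discs in $R_\beta$. If $a_\beta<\theta_\beta$, the discs just above $\mu_*$ lie in $R_\beta$, a contradiction. So $a_\beta\ge\theta_\beta$ for all colors, and equality holds for all of them.

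Step 2 now applies to every color. Since $\sum\xi_\beta=w$, we get (b). The $\mathfrak m$-adic valuation is mixed, so $m'=(1-\theta_\beta)m$, and (a) follows.

Near $\mu_*$, consider the first disc where the colors separate. It is mixed. Each orbit of subdiscs of positive weight misses some color, so it is not mixed and has only one color. Along this edge $g_\beta=(1-\theta_\beta)w$, and $g_\beta$ is constant on the subdiscs of color $\beta$. So $g_\beta/\ell$ strictly decreases from $(1-\theta_\beta)s$ as we enter the side $\beta$. Lemma \ref{side} gives (c).

Finally, by (b) the whole side $\beta$ lies in $R_\beta$. So for small $\delta$ the set $\Omega^+$ is connected and contains the side up to a collar. Thus (d) was proved in Step 2.
\end{proof}

On each side, $\xi_\beta$ and $g_\beta$ are the sum of a unit and a nonnegative multiple of $w$. It follows that
\begin{equation}\label{trunc}
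\hat\xi_\beta=\min(\xi_\beta,\theta_\beta s\ell),\qquad
\hat g_\beta=\min(g_\beta,(1-\theta_\beta)s\ell)
\end{equation}
extend to concave model functions. Indeed, with a slightly smaller $s$ they are multiples of $\ell$ near $\Delta$, and concavity passes to the limit.

We now keep one color and discard the others.

\begin{prop}\label{replace}
If $W$ has a rising edge, then there is a virtual surface $W'$ with fewer sheets of positive weight over the root. It has the following form, for small generic $0<\delta\ll\epsilon$. There is a nonempty set of forks of $T^{-\epsilon}$ whose inner sides are disjoint, and a chosen color $\beta$ at each, such that
\[
w'=\min\Big(w+\sum_\beta(\xi_\beta/\theta_\beta-w),\ s\ell\Big),\qquad
Z'=\min\big(Z,\ (s-\epsilon)\ell,\ (1+\delta)w\big).
\]
The weight $\omega'$ is $\omega/\theta_\beta$ on a chosen color, zero on the other colors of these forks, and $\omega$ elsewhere.
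\end{prop}

\begin{proof}
Proposition \ref{color} applies to every fork of $T^{-\epsilon}$, and its inner sides are its colors. Take a fork whose union of inner sides is maximal. Then take a maximal one among those on its outer side, and so on. By maximality the inner sides of the forks so chosen are disjoint, and they contain all other forks.

Let $T^\sharp$ be the union of $T^{-\epsilon}$ with the sets $\Omega_\beta=\{\xi_\beta>(1+\delta)\theta_\beta w\}$, for all colors of the chosen forks. It is a tube by Proposition \ref{color}(b), and it is $1$-acyclic by Lemma \ref{lef}. It consists of a central part $A$ and an inner side $A_\beta$ for each color. The part of $\Omega_\beta$ between the fork and $\Delta$ is a mapping cylinder over the inner torus, so $H_1(A_\beta)=\Z$ by (d).

We claim that there is no fork on $\partial\Omega_\beta$ outside $T^{-\epsilon}$. Suppose there is one. For generic $\delta$, the ratio $w/g_\beta$ is not constant along its edge of $\K$. Define a function $\xi$ as before, with share $1$ on one inner side of this fork, $0$ on the others and the average on the outer side. On a side with share $a$, the function $\xi-aw$ is a unit. All sides but one lie in $A_\beta$, and on these $g_\beta$ is a positive unit too. The ratio of two such units is constant, by the maximum principle on the graph, since the side has only one boundary point. So along the edge $\xi-aw$ is a multiple of $g_\beta$ for two different values of $a$. Then $w/g_\beta$ is constant, a contradiction.

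Next we choose the colors. Since $H_1(T^\sharp)=0$, each inner torus maps onto $H_1(A_\beta)$. The kernel is generated by the primitive class $\lambda_\beta$ on which $g_\beta$ has degree zero. So $H_1(A)$ is generated by the images of the $\lambda_\beta$. At one fork all $g_\beta$ are multiples of $w$ along the edge. These images are therefore multiples $k_\beta\lambda$ of one primitive class on the outer torus.

The Galois group acts on the maximal open subdiscs at the fork through a cyclic group of rotations. All orbits other than the center give the same covering of tori, and hence the same $k_\beta$. The center gives $k_\beta=1$. So we can choose a color whose $k_\beta$ divides all the others. Then the union of $A$ with the chosen $A_\beta$ is $1$-acyclic.

Finally we identify $T'=\{w'>Z'\}$. At mixed points $w'=w$, so $T'$ agrees with $T^{-\epsilon}$ there. On the discs of a discarded color $w'$ is constant, so they lie in $T'$ only if their mixed boundary point does. On a chosen $R_\beta$ we have $w'=\xi_\beta/\theta_\beta$, and $T'$ agrees with $T^\sharp$ up to a small collar at the fork. So $T'$ is a $1$-acyclic tube without forks. The function $w'$ is concave by the argument for \eqref{trunc}, and equals $p_{\omega'}$ near the complement of $T'$. By Proposition \ref{color}(c), a sheet over the root has been discarded.
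\end{proof}

\section{Irreducibility of the Leading Forms}\label{irr}

\begin{thm}\label{start}
There is a root valuation with $G=u$.
\end{thm}

Suppose not. Then MacLane's algorithm ends at a root valuation $\mu_0$ where $G$ has at least two prime factors. This is a vertex of $\K$ whose disc orbit contains all sheets over the root. The prime factors of $G$ correspond to the orbits of its subdiscs that contain sheets.

Start with $W_0$. As long as $\mu_0$ is a branch point for $W_i$, Lemma \ref{branch} gives a rising edge, and Proposition \ref{replace} gives $W_{i+1}$. The level $s_i$ used at this stage exceeds that of $\mu_0$. By Proposition \ref{color}(b), $\mu_0$ is mixed for all forks used, so it stays outside the closure of the new tube. The process ends. We get $W_0,\dots,W_{j+1}$ and levels $s_0>\dots>s_j$, and $\ini_{\mu_0}(w_{j+1})$ is a power of a prime.

We first describe the leading form at admissible valuations that are mixed at each stage.

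\begin{lemma}\label{product}
Let $\mu$ be admissible and mixed for all forks used in constructing $W_k$, with $w_k(\mu)<Z_k(\mu)$. Assume that $\ini_\mu(w_k)$ is a power of a prime $G_1$ and that $G$ has other prime factors. If $\mu$ is thin, assume that $\{G=t=0\}$ has at least two orbits. Then there are $\psi,V',U$ as in Lemma \ref{zoom} such that all prime factors of $G$ lie in $\C[V'][U]\subset R$.
\end{lemma}

\begin{proof}
Let $G_1,G_2,\dots$ be the prime factors of $G$ in $\bar B[u]$. By Lemmas \ref{cone} and \ref{shape} they meet in a single orbit $P$. Let $\psi$ be its image in $\Spec\bar B$. All functions $w_i,\xi_\beta,g_\beta$ of the construction are logarithmic at $\mu$, and $w_i(\mu)=\mu(f)$. By \eqref{trunc} and Lemma \ref{cone}(b), their initial forms are products of the $G_i$ with nonnegative exponents. Since $g_\beta(\mu)=(1-\theta_\beta)\mu(f)$,
\begin{equation}\label{small}
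\deg_u\ini_\mu(g_\beta)=(1-\theta_\beta)\deg_uG\le(1-\theta_\beta)m.
\end{equation}
Loops in the smooth part of $\Spec R\setminus\{G=0\}$ lift to $S^5$, and there the degree of $g_\beta$ is the winding number of its initial form. We apply Proposition \ref{color}(a) to such loops and obtain two facts.

\emph{(i) If $\sigma$ is a homogeneous function on the normalization of $\{G_i=0\}$ that vanishes only over $P$, and to order one, then $\deg\sigma<\deg u$.} The exponent of $G_i$ changes at some stage between $w_0$ and $w_k$. So the direction $G_i$ at $\mu$ points into some $R_\beta$. By \eqref{small}, a meridian of $\{G_i=0\}$ shows that $G_i$ does not divide $\ini_\mu(g_\beta)$. Hence this form restricts to $\sigma^n$ for some $n>0$. A loop around $P$ in $\{G_i=0\}$, pushed slightly off, gives $n>\deg_u\ini_\mu(g_\beta)$. Comparing degrees proves (i).

\emph{(ii) Over the orbit $\psi$, the proportion of the zeros in $u$ that lie on $P$ is the same for all $\ini_\mu(w_i)$.} Otherwise this proportion is larger for some $\xi_\beta$ than for the $w_i$ of its stage. Take a circle in a $u$-line close to $\psi=0$, surrounding the zeros near one point of $P$. It lies in $N(R_\beta)$. The degree of $g_\beta$ on it is positive, since every $G_i$ contains $P$, and it is bounded by \eqref{small}. This is a contradiction.

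By Lemma \ref{cone}(c), $B_1=\bar B[u]/(G_1)$ is a homology cone. Suppose it is smooth along $P$. The restriction of $G_2$ is a power of the prime $\sigma$ of $P$, so $\sigma\in B_1$ by Lemma \ref{hensel}. By (i) $\sigma\in\bar B$, so $\sigma=\psi$. In this case put $U=G_1$. If $B_1$ is singular along $P$, Proposition \ref{class} gives $G_1=U^n-\psi^a$ with $P=\{U=\psi=0\}$. In both cases $G_1\in\C[\psi,U]$, the ideal $(\psi,U)$ of $\bar B[u]$ is prime, and $P$ is the only orbit of $\{G_1=0\}$ over $\psi$. By (ii) it is the only orbit of $\{G=0\}$ over $\psi$.

Let $i\ne1$. On the normalization of $\{G_i=0\}$, both $G_1$ and $\psi$ vanish only on the single orbit over $P$. So $G_i$ divides some $G_1^a-c\psi^b$. The homogeneous primes of $\C[\psi,U]$ are $\psi$, $U$ and the binomials $U^n-\lambda\psi^a$ with coprime exponents. They remain prime in $\bar B[u]$, because each of their components contains $P$, and $\psi,U$ are transverse coordinates there. Thus all $G_i$ lie in $\C[\psi,U]$.

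It remains to descend to $B$. Let $N$ be the degree of $G$ in $U$. The approximate $N$th root of $G$ has the form $U+c\psi^a$ and lies in $B[u]$. The coefficients in the expansion of $G$ in powers of it lie in $B$. Since $G$ is not a power of a prime, this puts a power of $\psi$ in $B$. In the thin case $\psi\ne t$, as there is only one orbit over $\psi$. So $\psi$ has a frame $V'$, by Lemmas \ref{good} and \ref{hensel}.

By \eqref{conductor}, every power of $\psi$ of degree at least $\deg u$ lies in $\C[V']$. Hence $U\in R$ and $G_i\in\C[V'][U]$. The ring $R/(V',U)$ embeds in $\bar B[u]/(\psi,U)$, so it is a domain. If $U$ divides $G$, then $\deg\psi<\deg U$ by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{start}]
Consider the last stage, from $W_j$ to $W_{j+1}$, and put $s=s_j$. At $\mu_0$ one orbit of subdiscs gains weight and all others lose theirs. So none is mixed, and each has a single color. Every chosen color has a sheet of positive weight over the root, and this sheet lies in the surviving orbit. Hence only one fork is used at this stage. From now on $\mu_*$, $\Delta$ and the colors refer to this fork.

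We construct a path of admissible valuations $\mu$ from $\mu_0$, along which the level increases. As long as the level is less than $s$, it will have these properties:
\begin{enumerate}
\item $\mu$ is mixed for all forks used;
\item the forms $\ini_\mu(\xi_\beta)$ are pairwise coprime, and if $\mu$ is thin their zero sets on $t=0$ are disjoint;
\item $\ini_\mu(w_{j+1})$ is a power of a prime.
\end{enumerate}
They hold at $\mu_0$. Given them, Lemma \ref{product} applies with $k=j+1$, once the last $\epsilon$ is small enough. Lemma \ref{zoom} then gives a segment $\mu_\rho$.

Inside the segment, the initial forms of $w_i$ and of the color functions of all stages are products of the $G_i\in\Lambda$. These are homogeneous for every $\rho$. So the initial forms and the values of these functions are constant while the level is less than $s$, and (1)--(3) persist. At $\rho_0$ the initial forms restrict on $t=0$ to the same products. This gives (1) and (2) there. By (2) the orbit where all components of $\{G=0\}$ meet is not on $t=0$. The zero set of $\ini(w_{j+1})$ has only one orbit on $t=0$, and each of its components contains that orbit. So it is irreducible, which is (3).

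\emph{The path reaches level $s$.} At a thin $\mu$ of level less than $s$ we have
\[
\hat\xi_\beta(\mu_*)=\theta_\beta s\,\ell(\mu_*)\ge\theta_\beta s\,\ell(\mu)Z_\mu(\mu_*)>\xi_\beta(\mu)Z_\mu(\mu_*).
\]
By Lemma \ref{cone}(b), the center of $\mu_*$ is a zero of every $\ini_\mu(\xi_\beta)$. So it is not on $t=0$. Normalize $\mu_*$ to have integer values. Then $Z_\mu(\mu_*)\deg t$ is a positive integer and $\ell(\mu_*)=\ell(\mu)Z_\mu(\mu_*)$. Hence $\mu(f)/\deg t\le s\,\ell(\mu_*)$. By the last statement of Lemma \ref{zoom}, after finitely many segments we reach a thin admissible $\mu$ of level exactly $s$.

At this $\mu$ the function $w_j$ is still logarithmic, and $w_j(\mu)<Z_j(\mu)$. The zero set of $\ini_\mu(w_j)$ has at least two orbits on $t=0$, and each belongs to one color.

\emph{This zero set is irreducible.} Let $D\subset\Proj R$ be one of its components, and let $Q$ be a point of $D$ on $t=0$, of color $\beta$. Just before $\mu$ on the path, the initial form of $g_\beta$ does not contain the factor corresponding to $Q$. Perturbing such a $\mu_\rho$ in the direction of that factor gives a valuation centered at $Q$ with $\hat g_\beta=\hat g_\beta(\mu)Z_\mu$. By Lemma \ref{cone}(a) this equality holds for all valuations centered at $Q$. Since $Q$ lies on $t=0$, they all satisfy
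\begin{equation}\label{strict}
\hat g_\beta<(1-\theta_\beta)s\ell.
\end{equation}
At points of level greater than $s$, inequality \eqref{strict} holds exactly on the side $\beta$. Indeed, it holds there by Proposition \ref{color}(c). On the other colors $\xi_\beta\le\theta_\beta s\ell$ by Lemma \ref{side}, and on the remaining sides $g_\beta=(1-\theta_\beta)w_j$.

Let $v$ be a valuation close to $\mu$ in the direction of the generic point of $D$. Its level for $w_j$ exceeds $s$, and it is a limit of valuations centered at $Q$. So it lies in the closure of the side $\beta$. On the other hand $\ell(v)=\ell(\mu)Z_\mu(v)$, so \eqref{strict} fails at $v$ by Lemma \ref{cone}(a). Therefore $v\in\Delta$. Letting $v$ tend to $\mu$ shows that $\mu=\mu_*$, and that $D$ corresponds to an orbit of subdiscs of positive weight. There is only one such orbit, since $\mu_*$ is not a branch point.

So $\ini_\mu(w_j)$ is a power of a prime $G_0$, and $\{G_0=0\}$ has link with $H_1=0$ by Lemma \ref{cone}(c). We have $G_0\in B[u]$. This follows by taking an approximate root if $G$ is a power of $G_0$, and from Lemma \ref{product} with $k=j$ otherwise. But $\{G_0=t=0\}$ has at least two orbits, which contradicts Corollary \ref{thin}.
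\end{proof}

\section{Proof of the First Main Theorem}\label{proof1}

An admissible valuation with $G=u$ induces a divisorial valuation $v$ on $X$ with $\gr_v\OO_X=B$. The blow-up $X_v$ of its filtration is normal, with exceptional curve $\Proj B$. If $\Spec B$ is smooth along an orbit, then near the corresponding point $X_v$ is a cyclic quotient of $\C^2$ and the exceptional curve is the image of an axis. The converse also holds, since $\Spec B\setminus0$ is then locally a free quotient of $\C\times\C^*$.

\begin{prop}\label{nodes}
The valuation $v_*$ of any node is induced by an admissible valuation with $G=u$.
\end{prop}

\begin{proof}
Start with the valuation $v_0$ given by Theorem \ref{start}. Suppose we have reached $v\ne v_*$, and that in the thin case $v_*$ is not centered at $t=0$. Over a smooth orbit of $B$ the resolution of $X_v$ is a string, which contains no node. So $v_*$ is centered at a singular orbit $\psi$. This orbit has a frame by Lemma \ref{good}. Apply Lemma \ref{zoom} with $U=u$, lifted to $f$, and let $v_\rho$ be the induced valuations.

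For $\rho_0<\rho<1$ the graded ring of $v_\rho$ is $S'\otimes\C[V']$, with normalization $\C[t,\psi]$. It has at most two singular or exceptional orbits, so $v_\rho$ is not a node, and $v_*$ is centered at $t=0$ or at $\psi=0$. By the remark after Lemma \ref{zoom}, the center cannot pass from one to the other without being at neither for some rational $\rho$. So it stays at $\psi=0$, and at $\rho_0$ it is not at $t=0$. We can therefore continue until we reach $v_*$.

It remains to see that the process stops. By the same remark $v_0$ is always centered at $t=0$. So $v_\rho$ lies on the path from $v_0$ to $v_*$ in the graph of a fixed good resolution. On $X_{v_\rho}$ the exceptional curve has square $-1/\Pi$, where $\Pi$ is the product of the two isotropy orders. By unimodularity $\Pi$ is also the product of the determinants of the two branches. Each isotropy order divides the corresponding determinant, so they are equal.

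Thus $\deg\psi/\deg t$ is the ratio of the two determinants. On each edge of the path these are positive linear functions of the weights of $v_\rho$, so the ratio is bounded. In the notation of the proof of Lemma \ref{zoom}, $\mu(f)=Ne\le N_1\deg\psi$. So $\mu(f)/\deg t$ is bounded, and by that lemma the process stops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Consider a leaf, attached to the node $v_*$, and let $B=\gr_{v_*}\OO_X$ be as in Proposition \ref{nodes}. The string of the leaf contracts to a cyclic quotient point of $X_{v_*}$. It corresponds to an exceptional orbit $z$ along which $B$ is smooth. The ideal of this orbit is generated by powers of $z$. This is Lemma \ref{good}, or the definition of thin if $z=t$. By smoothness one of these powers is $z$ itself, so $z\in B$.

Let $h\in\OO_X$ have initial form $z$. The strict transform of $\{h=0\}$ meets the exceptional curve of $X_{v_*}$ only at the given point. In the local cover $\C^2$ it is smooth and transverse to the exceptional axis. So it can be taken as the second axis, and in the resolution it meets the last curve of the string transversely. Thus $h$ is an end-curve function, and Theorem \ref{endcurve} applies.
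\end{proof}

\section{Proof of the Second Main Theorem}\label{proof2}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1} the singularity is of splice type. N\'emethi and Okuma \cite{NO} proved the Casson Invariant Conjecture for all singularities of splice type with integral homology sphere link. So the link determines the signature of the Milnor fiber. By the formulas of Durfee and Laufer, the signature is $-8p_g-K^2-b_2$ and the Milnor number is $12p_g+K^2+b_2$, where $K^2$ and $b_2$ are read from the resolution graph. So the link determines the geometric genus and the Milnor number. N\'emethi \cite{Nem} computes the multiplicity of a singularity of splice type from its resolution graph.
\end{proof}

Theorem \ref{thm1} also gives an obstruction that can be read from a diagram. For example, the two-node diagram with weights $(2,3,1;2,3,37)$ from \cite[\S3]{Wah} fails the semigroup condition, so it is not the diagram of a hypersurface. With Pedersen's theorem the obstruction carries over to universal abelian covers.

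\begin{cor}
Let $Y$ be a normal surface singularity with rational homology sphere link, whose splice diagram has pairwise coprime weights at each node. If the universal abelian cover of $Y$ is a hypersurface, then the diagram satisfies the semigroup condition and the cover is given by splice type equations for it.
\end{cor}

\begin{proof}
By \cite{EN} there is an integral homology sphere with the same diagram. Manifolds with the same diagram have homeomorphic universal abelian covers \cite[Theorem 2]{Ped}, so this homology sphere is the link of the cover. Now apply Theorem \ref{thm1}.
\end{proof}

\end{document}
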